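\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\F{\mathcal{F}}
\def\RR{\mathcal{R}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Invariant measures and synchronization for stochastic conservation laws on the line with non-convex flux}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a scalar conservation law on the real line, inviscid or viscous, driven by a spatially homogeneous gradient noise. The flux need not be convex or bounded from below: every polynomial of degree at least two is allowed. We show that homogeneous solutions with the same mean synchronize, whatever this mean is, so that each mean carries at most one invariant measure. For every mean near which the effective flux is not affine, we construct an attracting stationary solution which is a function of the past of the noise. These means form a closed set, unbounded in both directions.
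\end{abstract}

\tableofcontents

\section{Introduction}

A scalar conservation law driven by a random force is expected to forget everything about its initial state except the mean, and to approach a stationary solution determined by the past of the force. This is the one force--one solution principle. On the circle, it was proved for the inviscid Burgers equation by E, Khanin, Mazel, Sinai \cite{EKMS}. Debussche and Vovelle \cite{DV15} obtained existence and uniqueness of the invariant measure on a torus for non-degenerate sub-quadratic fluxes, with no convexity.
\smallskip

On the line there is no Poincar\'e inequality, and even a bound uniform in time is delicate. For the Burgers flux, the principle is due to Bakhtin, Cator, Khanin \cite{BCK} and Bakhtin \cite{Bakhtin} in the inviscid case, and to Bakhtin and Li \cite{BL} in the viscous case. For a Gaussian noise which is white in time, see Dunlap, Graham, Ryzhik \cite{DGR} and Li \cite{Li}. This theory relies on the shear invariance of the Burgers equation and on the Lax--Oleinik or Cole--Hopf formula. The extension to other convex fluxes is one of the problems raised by Bakhtin and Khanin \cite{BK}.
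\smallskip

To our knowledge, the best result on the line without convexity is that of Drivas, Dunlap, Graham, La, Ryzhik \cite{DDGLR}. They treat kick forcing, a uniformly positive (possibly nonlinear) viscosity, and a flux lying between $C^{-1}|u|^q-C$ and $C(1+u^2)$, with $q>1$. They show that each mean carries at most one ergodic invariant measure, and that there is one for a non-explicit, possibly very sparse, unbounded set of means. As they point out, their method gives no stability or convergence result.
\medskip

We prove here convergence, and the one force--one solution principle for every invariant measure with a given mean. We also remove the viscosity, the lower bound on the flux and the restriction to quadratic growth. The inviscid equation with flux $u^3$ or $u^4-u^2$ is a typical example.
\medskip

Let $(\Omega,\F,\P,(\F_t)_{t\in\R})$ carry an $(\F_t)$-white noise $\xi$ on $\R_t\times\R_x$. We fix $g\in C_c^\infty((-1,1))$, $g\not\equiv0$, and set
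$$
V(t,x)=\int_0^t\int_\R g(x-y)\,\xi(ds,dy),\qquad W=\partial_xV,
$$
as well as $\sigma_0=\|g\|_{L^2}$ and $\sigma_1=\|g'\|_{L^2}$. Given $\nu\ge0$, the equation is
\begin{equation}\label{SCL}
du+\partial_xA(u)\,dt=\nu\,\partial_x^2u\,dt+dW,\qquad x\in\R.
\end{equation}
The flux $A\in C^2(\R)$ satisfies, for some integer $m\ge2$,
\begin{align}
&|A(p)|+|A'(p)|+|A''(p)|\le C(1+|p|)^m,\label{H1}\\
&|A(p)|/|p|\to\infty\quad\text{as }|p|\to\infty,\label{H2}\\
&A\text{ is affine on no interval of positive length.}\label{H3}
\end{align}
Solutions are defined in Section~\ref{sec:sol}. We write $u^p_s$ for the solution equal to the constant $p$ at time $s$, and simply $u^p$ when $s=0$.
\medskip

A random field, or a family of fields, is \emph{homogeneous} if its joint law with $\xi$ is invariant under translations in $x$. For such a field $w$, we set
$$
\<w\>=\E\int_0^1w\,dx,\qquad \|w\|_q=\<|w|^q\>^{1/q}.
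$$
We say that $w$ \emph{has mean} $\rho$ if $x^{-1}\int_0^xw\to\rho$ almost surely as $|x|\to\infty$. An ergodic field has mean $\<w\>$. A \emph{homogeneous datum} is an $\F_0$-measurable homogeneous field whose norms $\|\cdot\|_q$, $q<\infty$, are all finite. An \emph{invariant measure} is the law on $L^1_{\rm loc}(\R)$ of a homogeneous datum whose solution has the same law at all times. We enlarge $\Omega$ when needed to carry a datum with a given law.

\begin{theorem}[Invariant measures]\label{th:main}
Let $\nu\ge0$ and assume \eqref{H1}--\eqref{H3}.
\begin{enumerate}
\item[(i)] For all $\rho\in\R$ and $q<\infty$, $\sup_{t\ge0}\|u^\rho(t)\|_q<\infty$. The effective flux
$$
\bar A(\rho)=\lim_{T\to\infty}\frac1T\int_0^T\<A(u^\rho(t))\>\,dt
$$
exists, and the closed set
$$
\RR=\{\rho\in\R;\ \bar A\text{ is affine on no neighbourhood of }\rho\}
$$
is unbounded from above and from below.
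\item[(ii)] For $\rho\in\RR$, the limit $U^\rho(t)=\lim_{s\to-\infty}u^\rho_s(t)$ exists in every norm $\|\cdot\|_q$, $q<\infty$. It is a solution of \eqref{SCL} with mean $\rho$, stationary in space and time, and $U^\rho(t)$ is a function of the noise before time $t$. In particular {\rm there is an invariant measure with mean $\rho$}.
\item[(iii)] For {\rm every} $\rho\in\R$ and every homogeneous datum $u_0$ with mean $\rho$,
\begin{equation}\label{sync}
\lim_{t\to\infty}\|u(t)-u^\rho(t)\|_1=0.
\end{equation}
{\rm There is at most one invariant measure with mean $\rho$}. Whenever there is one, the conclusion of (ii) holds and $\|u(t)-U^\rho(t)\|_1\to0$.
\end{enumerate}
\end{theorem}

Hypothesis \eqref{H3} is used only in (iii). The proof of (ii) also gives quantitative information.

\begin{proposition}[Rate of convergence and size of $\RR$]\label{prop:quant}
For all $\rho$ in a dense subset of $\RR$,
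\begin{equation}\label{rate}
\|u^\rho(T)-U^\rho(T)\|_1\le C_\rho\Big(\frac{\log T}{T}\Big)^{1/4},\qquad T\ge2.
\end{equation}
If $A$ is a polynomial of degree $d\ge3$, then for large $|p|$
\begin{equation}\label{gaps}
{\rm dist}(p,\RR)\le C|p|^{-(d-2)/3}(\log|p|)^{1/4}.
\end{equation}
\end{proposition}

\begin{remark}[Affine pieces]
For the Burgers flux, shear invariance gives $\bar A(p)=\bar A(0)+p^2/2$, so $\RR=\R$. We do not prove that $\RR=\R$ in general. If $\bar A$ is affine near $\rho$, we obtain uniform bounds, synchronization and uniqueness, but the existence of an invariant measure with mean $\rho$ is left open. The condition $\rho\in\RR$ is the counterpart, for the effective flux, of the condition for the decay of periodic deterministic solutions (Dafermos \cite{Dafermos}).
\end{remark}

\begin{remark}[Discrete models]
Statements of a similar form are known for queues in series (Mairesse, Prabhakar \cite{MP} and Prabhakar \cite{Prabhakar}), for attractive particle systems with bounded occupation numbers (Bahadoran, Guiol, Ravishankar, Saada \cite{BGRS}) and for last-passage percolation (Janjigian, Rassoul-Agha, Sepp\"al\"ainen \cite{JRS}). In these models tightness comes from a sign or a bound on the conserved quantity. Neither is available for \eqref{SCL}.
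\end{remark}

Section~\ref{sec:sol} introduces the solutions and their periodic approximations. The Cauchy problem is solved in Appendix~\ref{app}. The main new tool is Lemma~\ref{lem:cross} in Section~\ref{sec:exist}, which takes the place of a variational formula. It says that a solution which starts below $a$ on average can lie above $u^c$ at a point only if the primitives of the solutions $u^p$, $a\le p\le c$, are nearly affine in $p$ at this point. Its proof is a Sturm-type argument, in the tradition of Matano \cite{Matano} and Angenent \cite{Angenent}. We combine it with a concentration estimate, which yields the effective flux with a rate. Concentration was used for this last purpose in non-convex homogenization by Armstrong, Cardaliaguet \cite{AC} and by Davini, Saona, Ziliotto \cite{DSZ}. Synchronization is proved in Section~\ref{sec:unique}, by combining the $L^1$ contraction with periods of small noise, as is done on the torus in \cite{DV15}. On the line the noise is never small everywhere, and we need Lemma~\ref{lem:cross} again to exploit an event on which it is small only locally.
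\smallskip

Constants denoted by $C$ may depend on $A$, $g$, $\nu$ and on the parameters fixed in the statement being proved. They never depend on the approximation parameters $L$ and $\eta$.

\section{Entropy solution}\label{sec:sol}

For a random field $w$, let
$$
[w]_q=\sup_{R\ge1}\Big(\frac1{2R}\,\E\int_{-R}^R|w|^qdx\Big)^{1/q}.
$$
This equals $\|w\|_q$ if $w$ is homogeneous. A datum $u_0$ is \emph{admissible} at time $s$ if it is $\F_s$-measurable and $[u_0]_q<\infty$ for all $q<\infty$.

\begin{definition}[Solution]\label{def:sol}
A solution of \eqref{SCL} with datum $u_0$ at time $s$ is an adapted process $u$, continuous from $[s,\infty)$ to $L^1(\Omega\times(-R,R))$ for every $R$, with the following properties: $u(s)=u_0$; each $[u(t)]_q$ is locally bounded in $t$; almost surely, $v=u-W$ satisfies $\partial_tv+\partial_xA(u)=\nu\partial_x^2u$ in the sense of distributions and, if $\nu=0$,
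\begin{equation}\label{entropy}
\partial_t|v-k|+\partial_x\big[\sgn(v-k)(A(u)-A(k+W))\big]+\sgn(v-k)\,\partial_xA(k+W)\le0
\end{equation}
for all $k\in\R$.
\end{definition}

All pointwise arguments will be made on a smooth periodic problem. For $L\ge16$, let $\T_L=\R/L\mathbb Z$. Let $V^L$, $W^L$ be defined like $V$, $W$, from the $L$-periodic extension of the restriction of $\xi$ to $\{|y|<L/2\}$. They coincide with $V$, $W$ for $|x|\le L/2-1$. For a periodic field we set
$$
|w|_{q,L}=\Big(\frac1L\,\E\int_{\T_L}|w|^qdx\Big)^{1/q}.
$$
A \emph{periodization} of $u_0$ is an $L$-periodic $\F_s$-measurable field $u_0^L$, equal to $u_0$ on $(-L/4,L/4)$, for which all these norms are finite. Unless otherwise stated, we take the periodic extension of $u_0$ from $[-L/2,L/2)$.
\smallskip

Let $\theta_\eta$ be a standard mollifier supported in $[-\eta,\eta]$. Let $\chi$ be a smooth function with values in $[0,1]$, supported in $(-\frac12,\frac12)$ and equal to $1$ on $[-\frac14,\frac14]$. For $\eta\in(0,1)$, set $A_\eta(p)=\chi(\eta p)(\theta_\eta*A)(p)$ and $\nu_\eta=\nu+\eta$. The $A_\eta$ satisfy \eqref{H1} uniformly and converge to $A$ in $C^1_{\rm loc}$. We denote by $u^{L,\eta}$ the solution of
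\begin{equation}\label{approx}
du+\partial_xA_\eta(u)\,dt=\nu_\eta\partial_x^2u\,dt+dW^L,\qquad u(s)=\theta_\eta*u_0^L.
\end{equation}
For each path of the noise, $u-W^L$ solves a semilinear heat equation with a smooth compactly supported nonlinearity. Hence \eqref{approx} has a unique global solution. It is smooth in $x$, depends continuously on the path, and is non-decreasing with respect to the datum.

\begin{theorem}[Cauchy problem on the line]\label{th:cauchy}
Every admissible datum has a unique solution. It is a measurable function of the datum and of the increments of the noise, and the following properties hold.
\begin{enumerate}
\item[(a)] Ordered data give ordered solutions. A homogeneous pair of data gives a homogeneous pair of solutions $u,\tilde u$; then $\<u(t)\>$ is constant and $\|(u(t)-\tilde u(t))^+\|_1$ is non-increasing.
\item[(b)] For $q\ge2$, both $\|u^p(t)-p\|_q$ and $|u^{p,L,\eta}(t)-p|_{q,L}$ are at most $\sigma_1\sqrt{qt}$.
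\item[(c)] For any periodization, $u^{L,\eta}(t)$ converges as $\eta\to0$ to a limit $u^L(t)$, in every norm $|\cdot|_{q,L}$ and locally uniformly in $t$. If $N\ge2+t-s$ bounds $|u_0^L|_{2m+1,L}$ and $\sup_{s\le r\le t}[u(r)]_{2m+1}$, then
\begin{equation}\label{local}
\E\int_{-L/16}^{L/16}|u(t)-u^L(t)|\,dx\le CN^{2m+3}L^{-1/2}.
\end{equation}
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app}. Note that (a) implies
\begin{equation}\label{lipp}
\|u^p_s(t)-u^{p'}_s(t)\|_1=|p-p'|.
\end{equation}

\begin{remark}[Potentials]
A solution $u$ of \eqref{approx} has a potential $H$, unique up to a constant, such that
$$
\partial_xH=u,\qquad\partial_t(H-V^L)=\nu_\eta\partial_x^2H-A_\eta(\partial_xH).
$$
The potential of $u^{p,L,\eta}_s$ which equals $px$ at time $s$ is denoted by $h^p_s$, or by $h^p$ if $s=0$. The difference $D$ of two potentials is $C^1$ in time and solves
\begin{equation}\label{eqD}
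\partial_tD+\beta\,\partial_xD=\nu_\eta\partial_x^2D,
\end{equation}
where $\beta$ is periodic in $x$ and continuous, together with all its $x$-derivatives.
\end{remark}

\section{Uniform bounds and stationary solutions}\label{sec:exist}

\subsection{A crossing lemma}

Given $a<b<c$ and a function $f$ of the variable $p$, we set
$$
\Delta f=f(b)-\frac{c-b}{c-a}f(a)-\frac{b-a}{c-a}f(c),\qquad\Gamma f=\frac{f(c)-f(a)}{c-a}.
$$
We write $\Delta h(T,x)$ and $\Gamma h(T,x)$ when $f(p)=h^p(T,x)$. In this subsection $L$, $\eta$ and the path of the noise are fixed, and we omit the superscripts $L,\eta$.

\begin{lemma}[Crossing]\label{lem:cross}
Let $u$ solve the equation in \eqref{approx} on $[0,T]$, with a smooth periodic datum $u(0)$. Let $a<b<c$ and
$$
e(y)=\sup\Big\{\int_I(u(0)-a)\,dx;\ I\text{ a compact interval with endpoint }y\Big\}\in[0,\infty].
$$
If $u(T,x)>u^c(T,x)$, then there is $y\in\R$ such that
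\begin{equation}\label{cross}
|\Delta h(T,x)|\le2e(y),\qquad(c-a)\,|\Gamma h(T,x)-y|\le2e(y).
\end{equation}
If $u(T,x)<u^a(T,x)$, the same holds with $c-u(0)$ in place of $u(0)-a$.
\end{lemma}

{\bf Proof:} The second statement follows from the first by changing $u$, $V^L$, $A_\eta(p)$ into $-u$, $-V^L$, $-A_\eta(-p)$. We may assume that the average of $u(0)$ over a period is at most $a$, since otherwise $e\equiv\infty$.
\smallskip

{\bf Step 1.} Let $z=u-u^c$. We claim that there is a continuous path $\gamma$ with $\gamma(T)=x$ and $z(t,\gamma(t))>0$ for all $t\in[0,T]$. By \eqref{eqD}, $\partial_tz+\partial_x(\beta z)=\nu_\eta\partial_x^2z$. With an auxiliary Brownian motion $B$, let
$$
dX_r=-\beta(T-r,X_r)\,dr+\sqrt{2\nu_\eta}\,dB_r,\qquad X_0=x.
$$
By the It\^o formula,
$$
z(T-r,X_r)\exp\Big(-\int_0^r\partial_x\beta(T-\tau,X_\tau)\,d\tau\Big),\qquad0\le r\le T,
$$
is a bounded continuous martingale. Stopped at its first zero, it still has expectation $z(T,x)>0$. With positive probability it therefore does not vanish on $[0,T]$. We take $\gamma(t)=X_{T-t}$ for one such sample, and $y=\gamma(0)$.
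\smallskip

{\bf Step 2.} Let $H$ be a potential of $u$, let $p\in[a,c]$ and $D=H-h^p$. Since $u^p\le u^c$, we have $\partial_xD>0$ along $\gamma$. Averages over a period are conserved, so $D(t,x'+L)\le D(t,x')$. For $\eps>0$, the function $D-\eps t$ thus attains its maximum over $\{0\le t\le T,\ x'\ge\gamma(t)\}$.

A maximum point is not on $\gamma$, because $\partial_xD>0$ there. At a maximum point off $\gamma$ with $t>0$, we would have $\partial_tD\ge\eps$, $\partial_xD=0$ and $\partial_x^2D\le0$, which contradicts \eqref{eqD}. So the maximum is attained at $t=0$. Letting $\eps\to0$, and using $p\ge a$, we get
$$
D(T,x)\le\sup_{y'\ge y}D(0,y')\le D(0,y)+e(y).
$$
The same argument, for the minimum of $D+\eps t$ over $\{x'\le\gamma(t)\}$, gives
$$
D(T,x)\ge\inf_{y'\le y}D(0,y')\ge D(0,y)-e(y).
$$
In other words, with $\ell=H(T,x)-H(0,y)$,
$$
|h^p(T,x)-py-\ell|\le e(y)\qquad\text{for all }p\in[a,c].
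$$
Neither $y$ nor $\ell$ depends on $p$. Applying $\Delta$ and $\Gamma$ gives \eqref{cross}. \qed

\subsection{Estimate of the potential}

We set $\Lambda_t(p)=\int_0^t\<A(u^p(r))\>dr$. We define $\Lambda^{L,\eta}_t(p)$ in the same way from $A_\eta$ and $u^{p,L,\eta}$, whose law is invariant under translations.

\begin{lemma}\label{lem:conc}
Let $t>0$ and $Z=\sup_x|h^p(t,x)-px+\Lambda_t^{L,\eta}(p)|$. There is a constant $C$, depending only on $g$, such that
$$
\P\big(Z>C\sqrt{t\log L}\big)\le C/L,\qquad\E Z\le C\sqrt{t\log L}.
$$
\end{lemma}

{\bf Proof:} We use the Gaussian concentration inequality \cite[Section 4.5]{Bogachev}: a measurable functional $F$ of a Gaussian process which is $\lambda$-Lipschitz along the Cameron--Martin space satisfies $\P(|F-\E F|>r)\le2e^{-r^2/2\lambda^2}$.

Shift the white noise by a continuous function $f$ on $[0,t]\times\T_L$. The resulting change of $h^p$ is periodic, vanishes at time $0$, and solves \eqref{eqD} with the source $g*f$. By the maximum principle it is bounded by
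$$
\int_0^t\|g*f(r)\|_{L^\infty}dr\le\sigma_0\sqrt t\,\|f\|_{L^2((0,t)\times\T_L)}.
$$
This extends to $f\in L^2$ by density. The law of $h^p(t,x)-px$ does not depend on $x$. Averaging the equation for $h^p$ over a period shows that its expectation is $-\Lambda_t^{L,\eta}(p)$. Hence
$$
\P\big(|h^p(t,x)-px+\Lambda^{L,\eta}_t(p)|>r\big)\le2e^{-r^2/2\sigma_0^2t}.
$$
Take a grid of at most $2L^3$ points in $\T_L$, with mesh at most $L^{-2}$. The maximum over this grid exceeds $\sigma_0\sqrt{8t\log L}$ with probability at most $4/L$, and its expectation is at most $C\sqrt{t\log L}$. It differs from $Z$ by at most $L^{-1}\|u^{p,L,\eta}(t)-p\|_{L^2(\T_L)}$. By Theorem~\ref{th:cauchy}(b), this last variable has second moment at most $2\sigma_1^2t/L$. \qed

\subsection{The effective flux}

\begin{lemma}\label{lem:flux}
The limit $\bar A(p)=\lim_{t\to\infty}\Lambda_t(p)/t$ exists and
\begin{equation}\label{homog}
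|\Lambda_t(p)-t\bar A(p)|\le C\sqrt{t\log(2+|p|+t)},\qquad t>0,\ p\in\R.
\end{equation}
The function $\bar A$ is continuous, and $|\bar A(p)|/|p|\to\infty$ as $|p|\to\infty$.
\end{lemma}

{\bf Proof:} By \eqref{H1},
\begin{equation}\label{half}
|A(u)-A(\tilde u)|\le C|u-\tilde u|^{1/2}(1+|u|+|\tilde u|)^{m+1/2}.
\end{equation}
Theorem~\ref{th:cauchy}(b),(c) and the Cauchy--Schwarz inequality then give
\begin{equation}\label{LambdaL}
\limsup_{\eta\to0}|\Lambda_t^{L,\eta}(p)-\Lambda_t(p)|\le Ct\,(2+|p|+t)^{2m+2}L^{-1/4}.
\end{equation}
The periodic function $h^p-h^p_t+\Lambda_t^{L,\eta}(p)$ is bounded by $Z$ at time $t$. By \eqref{eqD}, it remains so at time $t+r$. Taking expectations, we obtain
$$
|\Lambda_{t+r}^{L,\eta}(p)-\Lambda_t^{L,\eta}(p)-\Lambda_r^{L,\eta}(p)|\le C\sqrt{t\log L}.
$$
Choose $L=(2+|p|+t+r)^{8m+12}$ and let $\eta\to0$. The errors \eqref{LambdaL} are then at most $C\sqrt{t+r}$. With $\varphi(t)=\sqrt{t\log(2+|p|+t)}$, this yields
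\begin{equation}\label{additive}
|\Lambda_{t+r}(p)-\Lambda_t(p)-\Lambda_r(p)|\le C\varphi(t+r).
\end{equation}
Since $\varphi(2^jt)\le2^{j/2}\sqrt{j+1}\,\varphi(t)$, the sequence $2^{-j}\Lambda_{2^jt}(p)$ converges, and its limit is within $C\varphi(t)$ of $\Lambda_t(p)$. By \eqref{additive}, this limit is additive in $t$. It is also locally bounded, hence linear. This proves \eqref{homog}.
\smallskip

Each $\Lambda_t$ is continuous by \eqref{lipp} and \eqref{half}, so $\bar A$ is continuous by \eqref{homog}. For $t\le1$, all moments of $Y=u^p(t)-p$ are bounded uniformly in $p$. The event $\{|Y|>|p|/2\}$ thus has probability $O(p^{-2})$, and it contributes at most $C\E(1+3|Y|)^m\le C$ to $\<|A(u^p(t))|\>$. By \eqref{H2}, $A$ has a constant sign near $+\infty$ and near $-\infty$. For large $|p|$ we get
$$
|\Lambda_1(p)|\ge\tfrac12\min_{|p'-p|\le|p|/2}|A(p')|-C.
$$
The last assertion follows from \eqref{H2} and \eqref{homog} with $t=1$. \qed
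\medskip

In particular $\bar A$ is affine on no half-line, so $\RR$ is unbounded in both directions.

\subsection{Comparison of solutions started at different times}

\begin{proposition}\label{prop:order}
Let $M,K\ge1$. There is a constant $C_*$ with the following property. If $-M\le a<b<c\le M$, $S\ge2$, $1\le T\le S$ and
\begin{equation}\label{thresh}
T\,|\Delta\bar A|\ge C_*\sqrt{S\log S},
\end{equation}
then
$$
\|(u^a_{-S}(0)-u^c_{-T}(0))^+\|_1+\|(u^a_{-T}(0)-u^c_{-S}(0))^+\|_1\le C_*S^{-K}.
$$
\end{proposition}

{\bf Proof:} We treat the first term. The second is handled in the same way, with the second statement of Lemma~\ref{lem:cross}. Let $L=S^{8m+12+2K}$ and $E=C\sqrt{S\log S}$, with $C$ large. By \eqref{homog} and \eqref{LambdaL}, $|\Lambda_T^{L,\eta}(p)-T\bar A(p)|\le E$ for $p=a,b,c$ and small $\eta$. By Lemma~\ref{lem:conc}, outside an event of probability $C/L$ we have, for all $x$ and for $p=a,b,c$,
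$$
|h^a_{-S}(-T,x)-ax+\Lambda^{L,\eta}_{S-T}(a)|\le E,\qquad|h^p_{-T}(0,x)-px+T\bar A(p)|\le2E.
$$
We apply Lemma~\ref{lem:cross} on $[-T,0]$ to $u=u_{-S}^{a,L,\eta}$. The first bound gives $e\le2E$. If $u(0,x)>u^{c,L,\eta}_{-T}(0,x)$ for some $x$, then \eqref{cross} and the second bound give $T|\Delta\bar A|\le8E$. For $C_*$ large, this is excluded by \eqref{thresh}.

The two periodic solutions are thus ordered at time $0$, outside an event of probability $C/L$. By Theorem~\ref{th:cauchy}(b) and the Cauchy--Schwarz inequality,
$$
\E\int_0^1\big(u^{a,L,\eta}_{-S}(0)-u^{c,L,\eta}_{-T}(0)\big)^+dx\le CS^{1/2}L^{-1/2}.
$$
We let $\eta\to0$ and use \eqref{local}, which adds $CS^{2m+3}L^{-1/2}\le CS^{-K}$. \qed

\subsection{Conclusion and proof of the existence statements}\label{sec:concl}

{\bf Step 1: convergence in $\|\cdot\|_1$.} Let $\RR_2$ be the set of $\rho$ for which there is $\kappa>0$ such that, for all small $\eps$,
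$$
\big|\bar A(\rho)-\tfrac12\bar A(\rho-\eps)-\tfrac12\bar A(\rho+\eps)\big|\ge\kappa\eps^2.
$$
This is a dense subset of $\RR$. Indeed, suppose that $\bar A$ is not affine on $[a,c]$. Let $f$ be the difference between $\bar A$ and its chord, with the sign chosen so that $\max f>0$. For small $\kappa$, the function $f(p)-\kappa(p-a)(c-p)$ has a maximum point in $(a,c)$, and this point belongs to $\RR_2$.
\smallskip

Let $\rho\in\RR_2$, let $T$ be large and $T\le S\le2T$. The triple $(\rho-\eps,\rho,\rho+\eps)$ satisfies \eqref{thresh}, with $K=1$, for $\eps=C_\rho(\log T/T)^{1/4}$. The fields $u^\rho_{-S}(0)$ and $u^\rho_{-T}(0)$ have the same expectation. Hence, by \eqref{lipp} and Proposition~\ref{prop:order},
\begin{equation}\label{cauchy}
\|u^\rho_{-S}(0)-u^\rho_{-T}(0)\|_1=2\|(u^\rho_{-S}(0)-u^\rho_{-T}(0))^+\|_1\le4\eps+2C_*/S.
\end{equation}
Summing over dyadic times, we see that $u^\rho_{-T}(0)$ converges at the rate $(\log T/T)^{1/4}$. After a shift in time, this is \eqref{rate}. By \eqref{lipp}, the Cauchy property extends from $\RR_2$ to its closure $\RR$.
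\medskip

{\bf Step 2: moments.} Consider the assertion that $\|u^\rho(t)\|_q\le C_{\rho,q}(1+t)^\alpha$ for all $\rho$, $q$ and $t$. It holds for $\alpha=\frac12$. Assume it for some $\alpha>0$, and fix $\rho$ and $q$. We use the interpolation inequality
\begin{equation}\label{interp}
\|w\|_q\le\|w\|_1^\vartheta\|w\|_{2q}^{1-\vartheta},\qquad\vartheta=\frac1{2q-1}.
\end{equation}
As $\bar A$ is not affine on $[\rho,\infty)$, there is a triple with $a=\rho$ and $\Delta\bar A\ne0$. For large $S$, Proposition~\ref{prop:order} applies with $T=S^{2/3}$ and $K=q$. By \eqref{interp} and Theorem~\ref{th:cauchy}(b), $\|(u^\rho_{-S}(0)-u^c_{-T}(0))^+\|_q\le C$. Therefore
$$
\|u^\rho(S)^+\|_q\le C+\|u^c(S^{2/3})\|_q\le CS^{2\alpha/3}.
$$
The negative part is treated with a triple such that $c=\rho$. The assertion thus holds with $2\alpha/3$ and, by iteration, with every $\alpha>0$.

For $\rho\in\RR_2$ and $T\le S\le2T$, \eqref{cauchy} and \eqref{interp} now give
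$$
\|u^\rho_{-S}(0)-u^\rho_{-T}(0)\|_q\le CT^{\alpha-\vartheta/5}.
$$
For small $\alpha$ this is summable over dyadic times, so $\sup_t\|u^\rho(t)\|_q<\infty$. Every real number lies between two points of $\RR_2$. By comparison, the bound holds for all $\rho$. This completes the proof of (i).
\medskip

{\bf Step 3: the stationary solution.} Let $\rho$ be such that $u^\rho_{-T}(0)$ converges in $\|\cdot\|_1$. By a shift in time, Step 2 and \eqref{interp}, $U^\rho(t)=\lim_{r\to-\infty}u^\rho_r(t)$ exists in every $\|\cdot\|_q$. It is a function of the noise before $t$. It commutes with the space-time shifts of the noise, so it is stationary.

By Theorem~\ref{th:cauchy}(a), the solution with datum $U^\rho(s)$ at time $s$ stays within distance $\|U^\rho(s)-u^\rho_r(s)\|_1$ of $u^\rho_r$. Letting $r\to-\infty$ shows that it equals $U^\rho$. Finally $\<U^\rho(t)\>=\rho$, and the spatial shifts of $\xi$ are ergodic, so $U^\rho(t)$ has mean $\rho$. This proves (ii).
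\medskip

{\bf Step 4: proof of \eqref{gaps}.} Let $t\le1\le|p|$. We expand $A$ at $p$ and use $\<u^p-p\>=0$ and Theorem~\ref{th:cauchy}(b). This gives $|\Lambda_t(p)-tA(p)|\le Ct^2|p|^{d-2}$. With $t=|p|^{-2(d-2)/3}$, \eqref{homog} then yields, for large $|p|$,
$$
|\bar A(p)-A(p)|\le C|p|^{(d-2)/3}\sqrt{\log|p|}.
$$
If $\bar A$ is affine on $[p-l,p+l]$ with $l\le1$, taking second differences gives
$$
l^2|p|^{d-2}\le C|p|^{(d-2)/3}\sqrt{\log|p|}.
$$
This implies \eqref{gaps}. \qed

\section{Synchronization, uniqueness of the invariant measure}\label{sec:unique}

Suppose that two solutions with the same mean do not synchronize. The solution started from their maximum at a late time then stays very close to their maximum, although it has a larger mean than either of them. We show that a period of small noise separates it from both, which is a contradiction.

\subsection{Reduction to bounded data}\label{sec:reduce}

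Let $u_0$ be a homogeneous datum with mean $\rho$. Let $w=\max(-K,\min(u_0,K))$, let $M_\ell w(x)=\ell^{-1}\int_x^{x+\ell}w$, and set $\hat u_0=\rho+w-M_\ell w$. Then
$$
\|\hat u_0-u_0\|_1\le2\|w-u_0\|_1+\|M_\ell u_0-\rho\|_1.
$$
By the ergodic theorem, this is arbitrarily small for large $K$ and $\ell$. In view of Theorem~\ref{th:cauchy}(a), it suffices to prove \eqref{sync} for the solution $u$ with datum $\hat u_0$. For this solution,
\begin{equation}\label{sandwich}
\<u(t)\>=\rho,\qquad u^{\rho-2K}\le u\le u^{\rho+2K}.
\end{equation}
Moreover $\hat u_0=\rho+\partial_xG$, where $G(x)=-\int_0^\ell(1-z/\ell)w(x+z)\,dz$ is bounded by $K\ell/2$. Take the periodization which equals $\rho+\partial_x(\chi(x/L)G)$ on $[-L/2,L/2)$. The potential of $u^{L,\eta}$ then differs from $h^\rho$ by a periodic function. By \eqref{eqD}, this function stays bounded by $K\ell/2$. Letting $\eta\to0$ and $L\to\infty$ in Theorem~\ref{th:cauchy}(c), we obtain for each $t$, almost surely,
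\begin{equation}\label{bddprim}
\Big|\int_0^x\big(u(t)-u^\rho(t)\big)\Big|\le K\ell,\qquad x\in\R.
\end{equation}

\subsection{Different means separate if the noise is small}

We say that a function $w$ satisfies $(P_r)$, with parameters $E,\kappa,L$, if
$$
\Big|\int_0^xw-rx\Big|<E+\kappa|x|\qquad\text{for }|x|\le L/2.
$$

\begin{proposition}\label{prop:small}
Let $r<\bar r$. There are $\kappa,\gamma_0>0$ such that, for every $E\ge1$, there are $T,\pi_1,L_0>0$ with the following property. For each $L\ge L_0$ there is an event $\Omega_L$, of probability at least $\pi_1$ and depending only on the noise in $[0,T]$, on which
$$
\int_0^1\big(\bar u^L(T)-\max(u^L(T),\tilde u^L(T))\big)\,dx\ge\gamma_0
$$
almost surely, whenever the admissible data $u_0$, $\tilde u_0$ satisfy $(P_r)$ and $\bar u_0$ satisfies $(P_{\bar r})$.
\end{proposition}

{\bf Proof:} {\bf Step 1: parameters.} By \eqref{H3}, we can choose two triples
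$$
r<a<b<c<a'<b'<c'<\bar r
$$
for each of which $\Delta A\ne0$. We take $\kappa$ so small that $r+5\kappa\le a$, $c'+5\kappa\le\bar r$ and, for both triples,
$$
40\kappa\le c-a,\qquad40\kappa|\Gamma A|<|\Delta A|.
$$
We set $\gamma_0=(a'-c)/2$ and $\eps=\min(1,\gamma_0/4)$. Given $E$, we choose $T$ such that, for both triples,
\begin{equation}\label{choiceT}
T\big(|\Delta A|-40\kappa|\Gamma A|\big)>16E+40\kappa+4.
\end{equation}

{\bf Step 2: constant data.} Let $J(x)=(1+x^2)^{1/2}$ and $\alpha=1/(m+1)$. For $\lambda>0$ chosen below and $\delta=\eps e^{-\lambda T}/2$, we define
$$
\Omega_L=\big\{|W^L|+|\partial_xW^L|\le\delta J^\alpha\text{ on }[0,T]\times\R\big\}.
$$
Let $p\in[r,\bar r]$. The periodic function $f=h^p-px+tA_\eta(p)-V^L$ vanishes at $t=0$ and solves
$$
\partial_tf=\nu_\eta(\partial_x^2f+\partial_xW^L)-A_\eta(p+\partial_xf+W^L)+A_\eta(p).
$$
We compare it on $\Omega_L$ with $\psi=\delta e^{\lambda t}J$. The first two $x$-derivatives of $\psi$ are bounded by $\delta e^{\lambda t}\le1$. If $f$ reaches $\psi$, there is a first contact, because $\psi\to\infty$ as $|x|\to\infty$. At this contact, \eqref{H1} gives
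$$
\lambda\psi\le\partial_tf\le(\nu+1+CJ^{m\alpha})(\delta e^{\lambda t}+\delta J^\alpha)\le C_1\psi,
$$
where $C_1$ depends only on $A,\nu,r,\bar r$. We take $\lambda=C_1+1$, so that $f<\psi$. In the same way $f>-\psi$. Thus, on $\Omega_L$,
\begin{equation}\label{ref}
|h^p(T,x)-px+TA_\eta(p)-V^L(T,x)|\le\eps,\qquad x\in[0,1],\ p\in[r,\bar r].
\end{equation}

{\bf Step 3: probability of $\Omega_L$.} The suprema of $|W|+|\partial_xW|$ over the boxes $[0,T]\times[n,n+1]$ have the same law and finite moments of all orders. They are therefore $o(|n|^\alpha)$ almost surely. So $J^{-\alpha}(W,\partial_xW)$ is a centred Gaussian variable in the separable Banach space $C_0([0,T]\times\R)^2$. Such a variable lies in any given ball around $0$ with positive probability. The event defined like $\Omega_L$, but with $W$ in place of $W^L$, thus has a probability $2\pi_1>0$.

By periodicity, the bound defining $\Omega_L$ need only be checked for $|x|\le L/2$, and $W^L=W$ for $|x|\le L/2-1$. On the remaining arc of $\T_L$, which has length $2$, the supremum of $|W^L|+|\partial_xW^L|$ has a law independent of $L$, while $J^\alpha\to\infty$. Hence $\P(\Omega_L)\ge\pi_1$ for $L\ge L_0$. We also require $L_0\ge2E/\kappa$.
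\smallskip

{\bf Step 4: separation.} Let $u_0$ satisfy $(P_r)$ and let $F(x)=\int_0^xu_0^L-rx$. The increment of $F$ over a period is at most $2E+\kappa L\le2\kappa L$ in absolute value. If $x=x'+nL$ with $|x'|\le L/2$, then $|x'|\le|x|$ and $|n|L\le2|x|$. Hence $|F(x)|\le E+5\kappa|x|$ on $\R$, and $|\theta_\eta*F(x)|\le2E+5\kappa|x|$ for small $\eta$. For an interval $I$ with endpoint $y$, we deduce
$$
\int_I(\theta_\eta*u_0^L-a)\le4E+10\kappa|y|+(5\kappa+r-a)|I|.
$$
So $e(y)\le4E+10\kappa|y|$ in Lemma~\ref{lem:cross}.

Suppose that, on $\Omega_L$, $u^{L,\eta}(T,x)>u^{c,L,\eta}(T,x)$ for some $x\in[0,1]$. Since $40\kappa\le c-a$, the second inequality in \eqref{cross} gives $|y|\le2|\Gamma h|+16E/(c-a)$. The first one then gives
$$
|\Delta h|\le16E+40\kappa|\Gamma h|.
$$
On the other hand, \eqref{ref} implies
$$
|\Delta h|\ge T|\Delta A_\eta|-2,\qquad|\Gamma h|\le1+T|\Gamma A_\eta|+\frac2{c-a}.
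$$
For small $\eta$, these three inequalities contradict \eqref{choiceT}. Thus $u^{L,\eta}(T)\le u^{c,L,\eta}(T)$ on $[0,1]$, and the same holds for $\tilde u^{L,\eta}$. The second statement of Lemma~\ref{lem:cross}, with the second triple, gives in the same way $\bar u^{L,\eta}(T)\ge u^{a',L,\eta}(T)$ on $[0,1]$. Finally, by \eqref{ref},
$$
\int_0^1\big(u^{a',L,\eta}(T)-u^{c,L,\eta}(T)\big)\,dx\ge a'-c-4\eps\ge\gamma_0.
$$
It remains to let $\eta\to0$. \qed

\subsection{Conclusion}

Let $u$ be the solution of Section~\ref{sec:reduce} and $\tilde u=u^\rho$. The function
$$
\delta(t)=\|(\tilde u(t)-u(t))^+\|_1=\tfrac12\|u(t)-\tilde u(t)\|_1
$$
is non-increasing. Assume that its limit $\delta_\infty$ is positive. For each integer $n\ge0$, let $\bar u_n$ be the solution with datum $\max(u(n),\tilde u(n))$ at time $n$. It dominates $\max(u,\tilde u)$, and $\<\bar u_n\>=\rho+\delta(n)$. For every $T$ we thus have
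\begin{equation}\label{noloss}
\big\|\big(\bar u_n-\max(u,\tilde u)\big)(n+T)\big\|_1=\delta(n)-\delta(n+T)\longrightarrow0\quad\text{as }n\to\infty.
\end{equation}
By \eqref{sandwich} and Theorem~\ref{th:maintheorem}(i), each norm $\|\cdot\|_q$ of $u$, $\tilde u$, $\bar u_n$ is bounded, uniformly in time and in $n$.
\smallskip

Let $X_n(x)=\int_0^x(u(n),\tilde u(n),\bar u_n(n))$. This sequence is bounded in $L^2(\Omega;H^1(-R,R))$ for every $R$. Along a subsequence, it therefore converges in law in $C(\R;\R^3)$ to a process $X$ with stationary increments, such that $\E\sup_{[0,1]}|X|^2<\infty$. By the ergodic theorem, $X(x)/x$ converges almost surely as $|x|\to\infty$ to a random vector $(s_1,s_2,s_3)$, with expectation $\E X(1)$. We have $s_1=s_2$ by \eqref{bddprim}, and $\E(s_3-s_1)=\delta_\infty>0$ by uniform integrability. The support of the law of this vector thus contains a point $\mathbf r=(r,r,\bar r)$ with $r<\bar r$.
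\smallskip

Let $\kappa,\gamma_0$ be given by Proposition~\ref{prop:small}. With positive probability, $(s_1,s_2,s_3)$ is within $\kappa/2$ of $\mathbf r$. So there is $E\ge1$ such that
$$
\pi_0=\P\big(|X(x)-\mathbf rx|<E+\kappa|x|\text{ for all }x\in\R\big)>0.
$$
Let $T,\pi_1,L_0$ correspond to $E$, and fix $L\ge L_0$. The same inequality, restricted to $|x|\le L/2$, defines an open subset of $C(\R;\R^3)$. For large $n$ in the subsequence, there is therefore an event in $\F_n$, of probability at least $\pi_0/2$, on which $u(n)$, $\tilde u(n)$ satisfy $(P_r)$ and $\bar u_n(n)$ satisfies $(P_{\bar r})$.

We apply Proposition~\ref{prop:small} on $[n,n+T]$, where the noise is independent of $\F_n$. We then return from the periodic solutions to the solutions on the line by \eqref{local}. This gives
$$
\big\|\big(\bar u_n-\max(u,\tilde u)\big)(n+T)\big\|_1\ge\tfrac12\gamma_0\pi_0\pi_1-CL^{-1/2},
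$$
with $C$ independent of $n$ and $L$. For large $L$, this contradicts \eqref{noloss}. We have proved \eqref{sync}.
\medskip

Let now $\mu$ be an invariant measure with mean $\rho$. By \eqref{sync}, $\mu$ is the limit of the laws of $u^\rho(t)$, so it is unique. For a datum with law $\mu$, let $\eps(t)=\|u(t)-u^\rho(t)\|_1$. This quantity depends only on $\mu$ and $t$, and it tends to $0$. Start a solution at time $-S$ from a datum with law $\mu$, independent of the noise. At any later time $-T\le0$, it has law $\mu$ and is independent of the future noise. Hence
$$
\|u^\rho_{-S}(0)-u^\rho_{-T}(0)\|_1\le\eps(S)+\eps(T),
$$
and Step 3 of Section~\ref{sec:concl} applies. Finally,
$$
\|u^\rho(t)-U^\rho(t)\|_1=\|u^\rho_{-t}(0)-U^\rho(0)\|_1\to0.
$$
Together with \eqref{sync}, this ends the proof of Theorem~\ref{th:maintheorem}. \qed

\appendix
\section{Solutions on the line}\label{app}

We prove Theorem~\ref{th:cauchy}. We use the doubling of variables of Kruzhkov \cite{Kruzhkov} and its stochastic form (Feng, Nualart \cite{FN} and Debussche, Vovelle \cite{DV10}). We give the details because the speed of propagation is unbounded. Throughout, $P=1+|u|+|\tilde u|$. We denote by $\Phi$ a smooth even convex function such that $|r|\le\Phi(r)\le|r|+\delta$, $\Phi''\le C/\delta$, and $\Phi'(r)=\sgn r$ for $|r|\ge\delta$.

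\subsection{Local estimate and uniqueness}

\begin{lemma}\label{lem:kato}
Let $u,\tilde u$ be solutions in the sense of Definition~\ref{def:sol}, each driven by $W$ or by a periodized noise. On an interval where the two noises coincide, almost surely,
\begin{equation}\label{kato}
\partial_t|u-\tilde u|+\partial_x\big[\sgn(u-\tilde u)(A(u)-A(\tilde u))\big]\le\nu\partial_x^2|u-\tilde u|.
\end{equation}
Suppose that the noises and the data coincide on $I=(-L/4,L/4)$, and that $\E\int_IP^{2m+1}\le ML$ on $[s,s+T]$. Then, on this time interval,
\begin{equation}\label{twostep}
\E\int_{-L/16}^{L/16}|u-\tilde u|\,dx\le CMT^{3/2}L^{-1/2}.
\end{equation}
\end{lemma}

{\bf Proof:} Let first $\nu>0$. Set $w=u-\tilde u$ and $Q=A(u)-A(\tilde u)$, so that $\partial_tw-\nu\partial_x^2w=-\partial_xQ$. Since $w,Q\in L^2_{\rm loc}$, we have $\partial_xw\in L^2_{\rm loc}$. The chain rule gives
$$
\partial_t\Phi(w)+\partial_x(\Phi'(w)Q)-\nu\partial_x^2\Phi(w)\le\Phi''(w)Q\,\partial_xw\le CP^m|\partial_xw|\mathbf 1_{0<|w|\le\delta}.
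$$
We obtain \eqref{kato} as $\delta\to0$.
\smallskip

Let now $\nu=0$. Fix a path and set $F(t,x,v)=A(v+W(t,x))$. We write \eqref{entropy} for $v=v(t,x)$ with $k=\tilde v(r,y)$, and for $\tilde v$ with $k=v$. We test both against $\phi(t,x)\theta_\tau(t-r)\theta_\eps(x-y)$, where $\phi\ge0$, and add. Here $\tau\le\eps$ is so small that $W$ and $\partial_xW$ vary by at most $\eps$ over a time $\tau$, near the support of $\phi$. The terms with a derivative of $\phi$ converge as $\eps\to0$ to the weak form of \eqref{kato}. The other terms are $\phi\,\theta_\tau\sgn(v-\tilde v)$ times
$$
\big[F(t,x,\cdot)-F(r,y,\cdot)\big]_{\tilde v}^{v}\,\theta_\eps'+\big(\partial_xF(r,y,v)-\partial_xF(t,x,\tilde v)\big)\theta_\eps.
$$
By \eqref{H1}, this expression is bounded by $CP^m(|v-\tilde v|+\eps)\eps^{-1}\mathbf 1_{|x-y|\le\eps}$, where $C$ depends on the path. Its contribution tends to $0$, by the Cauchy--Schwarz inequality and the continuity of translations in $L^2_{\rm loc}$.
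\smallskip

To prove \eqref{twostep}, we test \eqref{kato} against $\chi(2x/L)$ and take expectations. This gives $\E\int_{|x|<L/8}|u-\tilde u|\le CTM$. We then test against $\chi(4x/L)$, and use \eqref{half} and the Cauchy--Schwarz inequality. We obtain the bound
$$
CTL^{-1}(TM)^{1/2}(ML)^{1/2},
$$
which is \eqref{twostep}. \qed
\medskip

For two solutions on the line with the same datum, $M$ does not depend on $L$. Letting $L\to\infty$ in \eqref{twostep} proves uniqueness.

\subsection{Existence}

{\bf Step 1: moments.} Apply the It\^o formula to $\int_{\T_L}|u^{L,\eta}-p|^q$, with $q\ge2$. The flux term vanishes and the viscous term is non-positive. The It\^o correction is $\frac12q(q-1)\sigma_1^2\int_{\T_L}|u^{L,\eta}-p|^{q-2}$. By the H\"older inequality,
\begin{equation}\label{moments}
|u^{L,\eta}(t)-p|_{q,L}^2\le|u_0^L-p|_{q,L}^2+(q-1)\sigma_1^2(t-s).
\end{equation}

{\bf Step 2: the limit $\eta\to0$.} In this step only, $L$ is fixed and constants may depend on it. Let $u=u^{L,\eta}(t,x)$ and $\tilde u=u^{L,\eta'}(t,y)$. By the It\^o formula and the convexity of $\Phi$, the drift of $\Phi(u-\tilde u)$ is at most
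$$
-\partial_xQ-\partial_y\tilde Q+\big(\sqrt{\nu_\eta}\,\partial_x+\sqrt{\nu_{\eta'}}\,\partial_y\big)^2\Phi(u-\tilde u)+C\frac{|x-y|^2}{\delta},
$$
where
$$
Q=\int_{\tilde u}^u\Phi'(r-\tilde u)A_\eta'(r)\,dr,\qquad\tilde Q=\int_{\tilde u}^u\Phi'(u-r)A_{\eta'}'(r)\,dr.
$$
The two factors $\Phi'$ agree unless $r$ is within $\delta$ of an endpoint. Hence
$$
|Q-\tilde Q|\le C\delta P^m+\Big|\int_{\tilde u}^u|A_\eta'-A_{\eta'}'|\,dr\Big|.
$$
We multiply by $\theta_\eps(x-y)$, integrate by parts over $\T_L^2$ and take expectations. By \eqref{moments}, the contribution of $A'_\eta-A'_{\eta'}$ vanishes as $\eta,\eta'\to0$. So does the viscous term, which carries the factor $(\sqrt{\nu_\eta}-\sqrt{\nu_{\eta'}})^2$. On a bounded time interval we get
\begin{multline*}
\limsup_{\eta,\eta'\to0}\,\sup_t\,\E\iint|u-\tilde u|\,\theta_\eps(x-y)\\
\le\E\iint|u_0^L(x)-u_0^L(y)|\,\theta_\eps(x-y)+C\Big(\delta+\frac\delta\eps+\frac{\eps^2}\delta\Big).
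\end{multline*}
With $\delta=\eps^{3/2}$, the right-hand side tends to $0$ with $\eps$. We use this bound for the pairs $(\eta,\eta')$ and $(\eta',\eta')$. By the triangle inequality, $u^{L,\eta}$ is Cauchy for $|\cdot|_{1,L}$, uniformly in time. By \eqref{moments}, it is Cauchy for every $|\cdot|_{q,L}$.

The limit $u^L$ is a solution driven by $W^L$. Indeed, when $\nu=0$, the approximations satisfy \eqref{entropy} with the flux $A_\eta$ and the right-hand side $\eta\partial_x^2|v-k|+\eta|\partial_x^2W^L|$. Along an almost surely convergent subsequence, this passes to the limit for every $k$ such that $\{v=k\}$ is negligible. The other values of $k$ are reached by averaging the two one-sided limits.
\medskip

{\bf Step 3: the limit $L\to\infty$.} We take the standard periodizations, so that $|u_0^L|_{q,L}\le[u_0]_q$. By \eqref{twostep} and \eqref{moments}, on $\Omega\times(-L/16,L/16)$ the difference $u^{2L}(t)-u^L(t)$ has $L^1$ norm at most $CL^{-1/2}$ and $L^{8q}$ norm at most $CL^{1/(8q)}$. By interpolation, its $L^q$ norm is at most $CL^{-1/(4q)}$, locally uniformly in time.

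Along dyadic values of $L$, $u^L(t)$ therefore converges in every $L^q(\Omega\times(-R,R))$ to a limit $u(t)$. Summing from the dyadic value $L\in[16R,32R)$ shows that $[u(t)]_q$ is locally bounded. As in Step 2, $u$ is a solution. By construction it is a measurable function of the datum and of the increments of the noise, and it is non-decreasing in the datum.
\smallskip

By uniqueness, the solution map commutes with translations, so homogeneous data give homogeneous solutions. For these, the $x$-derivatives in \eqref{SCL} and \eqref{kato} have zero expectation, which gives (a). Property (b) follows from \eqref{moments}, since the law of $u^{p,L,\eta}$ is invariant under translations. Finally, \eqref{local} is \eqref{twostep} for $u$ and $u^L$, with $M=CN^{2m+1}$. \qed

% Second label for Theorem 1.
\setcounter{theorem}{0}\refstepcounter{theorem}\label{th:maintheorem}

\end{document}
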